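# All but finitely many hyperbolic hypergeometric groups are thin

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Fuchs, Meiri and Sarnak that all but finitely many integral hypergeometric monodromy groups of signature $(n-1,1)$ are thin. For $n\ge7$, every such group has a non-empty domain of discontinuity, with at most nine explicit exceptions, all of degree $9$. We also settle the last open case in degree $5$. The proof embeds the monodromy group in an extended hyperbolic reflection group whose mirrors are determined by a root lattice.

## 1. Introduction

Let $A,B\in \mathrm{GL}_n(\mathbb Z)$, $n\ge3$, be the companion matrices of two coprime products of cyclotomic polynomials. Up to sign, these polynomials are
$$f(t)=\det(1-tA),\qquad g(t)=\det(1-tB).$$
By Levelt's theorem [BH, Theorem 3.5], $H(f,g)=\langle A,B\rangle$ is the monodromy group of a hypergeometric equation of type ${}_nF_{n-1}$.

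The group is *hyperbolic* if it preserves a rational quadratic form $Q$ of signature $(n-1,1)$. It is then *thin* if it has infinite index in $\mathrm O_Q(\mathbb Z)$, and *arithmetic* otherwise. Two pairs $(f,g)$ are *equivalent* if they differ by interchanging $f$ and $g$, by $t\mapsto -t$, or by both. Equivalent pairs give conjugate groups $\langle H,-1\rangle$.

**Conjecture** (Fuchs–Meiri–Sarnak [FMS, Conjecture 2]). *All but finitely many hyperbolic hypergeometric groups are thin.*

### Previous results

Fuchs, Meiri and Sarnak showed that $n$ is odd and that the six groups with $n=3$ are arithmetic. They proved thinness for several infinite families and for many groups of small degree. Their method uses a "minimal distance graph" and the theorems of Vinberg and Nikulin on reflective lattices. As they note, there are families to which it does not apply.

In degree $5$ there are seventeen groups up to equivalence. Seven are thin by [FMS]; see [BS, Table 1]. Bajpai and Nitsche [BN] proved nine more thin by computer-assisted ping-pong. They left open the group with parameters
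$$\alpha=\left(0,\tfrac1{10},\tfrac3{10},\tfrac7{10},\tfrac9{10}\right),\qquad \beta=\left(\tfrac12,\tfrac15,\tfrac25,\tfrac35,\tfrac45\right).$$

### New results

Write $\Phi_q$ for the $q$-th cyclotomic polynomial.

**Theorem A.** *Let $H(f,g)$ be hyperbolic of degree $n\geq7$. Suppose that $(f,g)$ is not equivalent to one of the nine pairs $\big((1-t)^3h,\ (1+t)\Phi_q\big)$ of degree $9$ in the table below. Then the limit set of $H(f,g)$ is a proper subset of $\partial\mathbb H^{n-1}$. In particular $H(f,g)$ is thin.*

| $q$ | $h$ |
|---|---|
| $15$ | $\Phi_9$ |
| $20$ | $\Phi_7,\quad \Phi_9,\quad \Phi_3\Phi_{12}$ |
| $24$ | $\Phi_7,\quad \Phi_9$ |
| $30$ | $\Phi_7,\quad \Phi_3\Phi_5,\quad \Phi_3\Phi_{12}$ |

**Theorem B.** *The same conclusion holds for $f=(1-t)\Phi_{10}$, $g=(1+t)\Phi_5$, the case left open in [BN].*

Thinness follows from the statement about limit sets because an arithmetic group is a lattice, and the limit set of a lattice is the whole sphere. There are finitely many pairs in each degree, so **Theorem A proves the conjecture**.

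Quoting [FMS] and [BN] for the other sixteen groups of degree $5$, we obtain the following.

**Corollary.** *Every hyperbolic hypergeometric group of degree $n\ge5$ is thin, except possibly the nine groups in the table.*

We do not decide those nine groups. So the stronger possibility raised in a footnote of [FMS], that all the groups with $n\geq 5$ are thin, is reduced to these nine cases but is not settled here.

### Method

We adapt the method that Klimenko and Kopteva [KK] used to decide discreteness of two-generator Kleinian groups. They factor the generators into involutions and adjoin reflections, so that the enlarged group has a visible polyhedron. Where a dihedral angle is not a submultiple of $\pi$, they cut the polyhedron along the additional mirrors that this forces. They then apply Poincaré's theorem.

Here one generator is a point symmetry of hyperbolic space. We factor it as an inversion times a Euclidean point symmetry. The enlarged group contains inversions in spheres centred at certain points of a root lattice. The only bad dihedral angle is $2\pi/3$, and it is bisected by a forced mirror. Unlike in [KK], the extension need not have finite index, and we use it to confine the limit set.

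The role of point symmetries, and the relation with interlacing polynomials, were observed in [FMS]. The picture of Lorentzian roots as spheres centred at lattice points is familiar from Conway [C]. Standard facts about root lattices and Euclidean reflection groups are taken from [Bo] and [CS, Chapter 4]. No computer calculation is used.

## 2. A root lattice attached to the group

The *norm* of a vector $y$ is $(y,y)$. If $(y,y)=2\epsilon$ with $\epsilon=\pm1$, let $s_y(z)=z-\epsilon(z,y)y$ be the reflection in $y$.

**Lemma 1.** *Let $T$ be an isometry of a nondegenerate real quadratic space, and let $(y,y)=2\epsilon$. Then*
$$\frac{\det(1-tTs_y)}{\det(1-tT)}=1+\epsilon\sum_{k\ge1}(T^ky,y)\,t^k .$$
*If the two determinants are coprime, the vectors $T^ky$ span the space.*

*Proof.* We have $1-tTs_y=(1-tT)+\epsilon t\,(\cdot,y)Ty$. The formula is the determinant formula for a rank one perturbation. The orthogonal complement of all the $T^ky$ is $T$-invariant, and $T=Ts_y$ on it. So it is zero if the determinants are coprime. ∎

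### 2.1. Normalisation

Let $H(f,g)$ be hyperbolic, and let $V=\mathbb R^n$ carry the invariant form. Let $\mathrm O^+(V)$ be the group of isometries that preserve each half of the light cone. By Brouwer's theorem, an element of $\mathrm O^+(V)$ has an eigenvector of norm $\le 0$ with positive eigenvalue. Hence:

$(*)$ An element of $\mathrm O^+(V)$ whose eigenvalues are roots of unity fixes a nonzero vector of norm $\le0$.

The isometry $A^{-1}B$ differs from the identity by a map of rank one, so it is the reflection in some non-isotropic vector $v$. If $v$ had positive norm, then $A$ and $B$ would both lie in $\mathrm O^+(V)$ or both in $-\mathrm O^+(V)$. By $(*)$ they would share an eigenvalue, which is excluded. So we may scale $v$ to have $(v,v)=-2$.

Exactly one of $A,B$ lies in $\mathrm O^+(V)$. Interchanging them if necessary, we assume that $A$ does. Then $f(1)=0=g(-1)$ by $(*)$, so $1+A$ is invertible. The group acts on $\mathbb H^{n-1}$ through
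$$\Gamma=\langle A,\sigma\rangle\subset \mathrm O^+(V),\qquad \sigma(z)=-s_v(z)=-z-(z,v)v .$$

Put $v_k=A^kv$ and $\gamma_k=-(v_0,v_k)$. By Lemma 1 the $v_k$ span $V$, and
$$g/f=1+\sum_{k\ge1}\gamma_kt^k. \tag{1}$$
In particular every $\gamma_k$ is an integer.

### 2.2. The lattice

**Lemma 2.** *There are a Euclidean space $E$, a linear isometry $a$ of $E$, and a vector $\rho\in E$ of norm $2$ with the following properties.*

1. *The vectors $\rho_k=a^k\rho$ span $E$ and have integral inner products.*
2. *Define $S_0=0$, $S_{k+1}=S_k+\rho_k$ and $\lambda_k=S_k+S_{k+1}$ for $k\in\mathbb Z$. Then $|\lambda_j-\lambda_k|^2=2\gamma_{j-k}-4$.*
3. *With $f_0=\det(1-ta)$ and $g_0=\det(1-tas_\rho)$,*
$$\frac gf=\Big(\frac{1+t}{1-t}\Big)^2\,\frac{g_0}{f_0}. \tag{2}$$

*Proof.* Put $z=(1+A)^{-1}v$. A vector $y$ fixed by $\sigma A$ satisfies $(1+A)y=-(y,v)v$, so it is a multiple of $z$. Since $\sigma A$ is conjugate to $A\sigma=-B$, statement $(*)$ gives $(z,z)\le0$.

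Adjoin to $V$ an orthogonal vector $\eta$ of norm $-(z,z)\ge0$, and put $z_k=A^kz+(-1)^k\eta$. The $z_k$ are isotropic, and $z_k+z_{k+1}=v_k$. The product $(z_j,z_k)$ depends only on $j-k$; call it $-d_{j-k}$. Then
$$d_0=0,\qquad d_1=1,\qquad \gamma_k=d_{k-1}+2d_k+d_{k+1}.$$
By induction all $d_k$ are integers.

By $(*)$, $A$ fixes a nonzero vector $p_0\in V$ of norm $\le0$. The differences $z_{k+1}-z_k$ are orthogonal to $p_0$, so the form is positive semidefinite on their span. Let $E$ be this span modulo its radical, and let $\rho_k$ be the image of $z_{k+1}-z_k$. Then
$$(\rho_j,\rho_{j+k})=b_k:=d_{k-1}-2d_k+d_{k+1},\qquad b_0=2.$$
So $\rho_k\mapsto\rho_{k+1}$ extends to an isometry $a$, and (1) of the lemma holds with $\rho=\rho_0$.

Next, $|S_j-S_k|^2=2d_{j-k}$. Apply the parallelogram law to $S_k-S_0$ and $S_{k+1}-S_1$. It gives
$$|\lambda_k-\lambda_0|^2=8d_k-|\rho_k-\rho_0|^2=8d_k-4+2b_k=2\gamma_k-4 .$$
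The same calculation applies after shifting the indices, which proves the second assertion.

Finally, let $d(t)=\sum_{k\ge1}d_kt^{k-1}$. Equation (1) gives $g/f=(1+t)^2d(t)$, and Lemma 1 gives $g_0/f_0=(1-t)^2d(t)$. This proves (2). ∎

Put $m=\dim E$ and $\Lambda=\sum_k\mathbb Z\rho_k$. This is a positive definite integral lattice generated by vectors of norm $2$, so it is a root lattice. Let $R$ be its set of roots, that is, of vectors of norm $2$.

The $\rho_k$ span $E$, so $a$ permutes the irreducible components of $\Lambda$ cyclically. Thus
$$\Lambda=X_0\perp\dots\perp X_{\ell-1},\qquad \rho_k\in X_{k\bmod \ell},$$
where the $X_i$ are isomorphic lattices of type A, D or E.

### 2.3. Three types

Since $\rho$ is a cyclic vector, the eigenvalues $\zeta_j$ of $a$ are simple. Moreover $b_k=\sum_j\mu_j\zeta_j^k$, where $\mu_j>0$ is the squared length of the component of $\rho$ in the $\zeta_j$-eigenspace. Hence
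$$\frac{g_0}{f_0}=\frac12\sum_j\mu_j\,\frac{1+\zeta_jt}{1-\zeta_jt}. \tag{3}$$
On the unit circle this is $i$ times a positive combination of cotangents, so it vanishes between any two consecutive poles. Therefore $f_0$ and $g_0$ are coprime and squarefree, and their roots interlace.

The maps $a$ and $as_\rho$ have opposite determinants, and so do their negatives. So each of $1$ and $-1$ is a root of exactly one of $f_0,g_0$.

We may replace $(A,B)$ by $(-B,-A)$ without changing $\Gamma$. We call this *duality*. By (2), it replaces $(f_0(t),g_0(t))$ by $(g_0(-t),f_0(-t))$. A triple $(E,a,\rho)$ is determined up to isometry by the sequence $b_k$. So, by Lemma 1, duality replaces $(E,a,\rho)$ by $(E,-as_\rho,\rho)$. It does not change $\Lambda$: the map $-as_\rho$ preserves $\Lambda$, which gives one inclusion, and the other follows by symmetry.

If $g_0$ vanishes at both $1$ and $-1$, we apply duality. Three types remain, and in each the degree $n$ is found by cancelling common factors in (2).

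| Type | Real eigenvalues of $a$ | Parity of $m$ | $n$ |
|---|---|---|---|
| I | $1$ | odd | $m+2$ |
| II | $1,\ -1$ | even | $m+1$ |
| III | $-1$ | odd | $m$ |

In particular $n$ is odd. Duality preserves type III.

In types II and III, let $w$ be the vector with $aw=-w$ and $(w,\rho)=1$. Then $(w,\rho_k)=(-1)^k$, so $w$ is a primitive vector of the dual lattice $\Lambda^*$. Put
$$\Pi=E\ \text{ in type I},\qquad \Pi=\{x\in E:(x,w)=1\}\ \text{ in types II and III}.$$
All the $\lambda_k$ lie in $\Pi$. The Euclidean isometry
$$\varphi(x)=ax+2\rho$$
preserves $\Pi$ and satisfies $\varphi(\lambda_k)=\lambda_{k+1}$ and $\varphi^k(0)=2S_k$. In type III it has a unique fixed point $c$, and $c\in\Pi$.

## 3. The upper half-space model

Let $\widehat E=E\oplus\mathbb R^2$, where $(x;\alpha,\beta)$ has norm $|x|^2-2\alpha\beta$. Put
$$p=(0;0,1),\qquad [x,r]=\big(x;\,1,\,\tfrac12(|x|^2-r)\big).$$
Then
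$$([x,r],[y,r'])=\tfrac12\big(r+r'-|x-y|^2\big),\qquad ([x,r],p)=-1. \tag{4}$$

The boundary of the hyperbolic space of $\widehat E$ is $E\cup\{\infty\}$, where $x$ corresponds to $[x,0]$ and $\infty$ to $p$. A Euclidean isometry $\psi$ acts linearly on $\widehat E$ by $[x,r]\mapsto[\psi x,r]$ and $p\mapsto p$. The reflection in
$$e_y=[y,2]$$
acts on the boundary as inversion in the sphere of radius $\sqrt2$ about $y$.

By Lemma 2 and (4), the vectors $[\lambda_k,-2]$ have the same Gram matrix as the $v_k$. Their span contains a vector of negative norm, so it is nondegenerate. We may therefore identify $V$ with this span, with $v_k=[\lambda_k,-2]$. Then $A$ is the restriction of $\varphi$.

Extend $\sigma$ to $\widehat E$ by the formula $\sigma(z)=-z-(z,v)v$. Note that $\lambda_0=\rho$. The point symmetry $\iota(x)=2\rho-x$ acts as the identity on the plane spanned by the orthogonal vectors $v$ and $e_\rho$. It acts as $-1$ on the orthogonal complement of that plane. Hence
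$$\sigma=s_{e_\rho}\,\iota. \tag{5}$$

The group $\widehat\Gamma=\langle\varphi,\sigma\rangle$ preserves $V$ and restricts to $\Gamma$. So the two groups have the same limit set $L$. It lies in the boundary sphere $\Sigma\subset E\cup\{\infty\}$ of the hyperbolic space of $V$.

**Lemma 3.** *In types I and II, $\Sigma=\Pi\cup\{\infty\}$. In type III, $\Sigma=\{x\in\Pi:|x-c|=|c|\}$.*

*Proof.* The codimension of $V$ in $\widehat E$ is $0$, $1$ and $2$ in types I, II and III respectively. In types II and III, $V$ is orthogonal to $(w;0,1)$ because $(\lambda_k,w)=1$.

In type III the points $2S_k=\varphi^k(0)$ lie on the sphere $|x-c|=|c|$. The point $\lambda_k$ is the midpoint of a chord of length $2\sqrt2$ of this sphere, so $|\lambda_k-c|^2=|c|^2-2$. By (4), $V$ is also orthogonal to $[c,|c|^2]$.

By dimension, these vectors span $V^\perp$. The lemma follows. ∎

## 4. The enlarged group

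Put
$$Y=\Pi\cap(R+2\Lambda),\qquad D=\{x\in E:\ |x-y|^2\ge2\text{ for all }y\in Y\}.$$
Let $K$ be the group of Euclidean isometries of $E$ that preserve $Y$. Let $W$ be the group generated by the inversions $s_{e_y}$ for $y\in Y$. Then $K$ normalises $W$, so $G=WK$ is a group. We have $\rho\in Y$ and $\varphi,\iota\in K$. By (5),
$$\widehat\Gamma\subset G .$$

**Proposition 4.** *The orbit $G\cdot\infty$ does not meet $D$.*

*Proof.* Since $K$ fixes $\infty$, we have $G\cdot\infty=W\cdot\infty$.

*Step 1: the forced mirrors.* For distinct $y,y'\in Y$, the product
$$(e_y,e_{y'})=2-\tfrac12|y-y'|^2$$
is a nonpositive integer unless $\delta=y-y'$ is a root. In that case the exteriors of the two spheres meet at the angle $2\pi/3$. The reflection in the perpendicular bisector of $y$ and $y'$ is then
$$x\mapsto s_\delta(x)+\mu\delta,\qquad \mu=\tfrac12(|y|^2-|y'|^2).$$
Every element of $R+2\Lambda$ has norm $\equiv2\pmod 4$, so $\mu$ is even. Hence this reflection preserves $R+2\Lambda$. It also preserves $\Pi$, because $\delta$ is parallel to $\Pi$. So it preserves $Y$.

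Let $W_0$ be the group generated by all these bisector reflections. It is a reflection subgroup of the affine Weyl group of $R$, so it is discrete.

*Step 2: a Coxeter polyhedron.* Let $x\in D$, and choose a closed chamber $Z$ of $W_0$ containing $x$. The walls of $Z$ are given by inequalities $(\cdot,\delta)\le\mu$ with $\delta\in R$ and $\mu\in\mathbb Z$. Let $\Delta\subset \widehat E$ consist of the corresponding vectors $(\delta;0,\mu)$ together with the vectors $e_y$ for $y\in Y\cap Z$.

All elements of $\Delta$ have norm $2$. Distinct elements have nonpositive integral products:

- For two walls of $Z$, this is the standard property of a chamber.
- For a wall and $e_y$, the product is $(y,\delta)-\mu\le0$.
- For $e_y$ and $e_{y'}$, a positive product would force $y$ and $y'$ to be strictly separated by a mirror of $W_0$. This is impossible inside $Z$.

The reflections in the walls of $Z$ generate $W_0$, and every point of $Y$ is $W_0$-equivalent to a point of $Y\cap Z$. So $W$ is contained in the group generated by the reflections $s_\alpha$, $\alpha\in\Delta$. Also, since $x\in Z\cap D$,
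$$(\alpha,p)\le0\quad\text{and}\quad(\alpha,[x,0])\le0\qquad\text{for all }\alpha\in\Delta. \tag{6}$$

*Step 3: Poincaré's theorem in algebraic form.* Write $\omega\in W$ as a shortest word $s_{\alpha_1}\cdots s_{\alpha_r}$ with $\alpha_i\in\Delta$. Then each vector $s_{\alpha_1}\cdots s_{\alpha_{i-1}}\alpha_i$ is a nonnegative combination of elements of $\Delta$.

Indeed, the Gram matrix of the distinct vectors among the $\alpha_i$ is a generalised Cartan matrix. Its Weyl group has the Coxeter presentation [K, Proposition 3.13], so it maps onto the group generated by the $s_{\alpha_i}$. Our word is therefore reduced in that Weyl group, and the assertion is the positivity of roots [K, Lemma 3.11]. Linear independence is not needed, because the formal simple roots map equivariantly to the $\alpha_i$.

By (6), the vector
$$\omega p-p=\sum_{i=1}^r -(p,\alpha_i)\,s_{\alpha_1}\cdots s_{\alpha_{i-1}}\alpha_i$$
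is a nonnegative combination of elements of $\Delta$. Using (6) again,
$$(\omega p,[x,0])\le(p,[x,0])=-1 .$$
So $\omega p$ is not proportional to the isotropic vector $[x,0]$. That is, $\omega\infty\ne x$. ∎

For $x\in\Lambda\cap\Pi$ put
$$N(x)=\{\delta\in R:\ x+\delta\in Y\}.$$

**Proposition 5.** *We have $L\neq\Sigma$ if some point $x\in\Sigma\cap E$ satisfies one of the following conditions.*

- **(a)** $|x-y|^2>2$ *for all* $y\in Y$.
- **(b)** $x\in\Lambda\setminus Y$, *and the tangent space $T_x\Sigma$ is not contained in the span of $N(x)$.*

*Proof.* The closure of $G\cdot\infty$ is $\widehat\Gamma$-invariant and has at least two points. Its hyperbolic convex hull is then non-empty and invariant, so this closure contains $L$. It therefore suffices to find an open set that meets $\Sigma$ and misses $G\cdot\infty$.

In case (a), take the interior of $D$ and apply Proposition 4.

In case (b), apply the inversion $J(z)=(z-x)/|z-x|^2$. For $\delta\in N(x)$, the inequality $|z-x-\delta|^2\ge2$ becomes $(Jz,\delta)\le\frac12$. Every point of $Y$ outside $x+N(x)$ is at distance at least $2$ from $x$. Since $2-\frac12>\sqrt2$, we get
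$$J(D)\supset\{\xi:\ |\xi|>2,\ \ (\xi,\delta)\le\tfrac12\text{ for all }\delta\in N(x)\}. \tag{7}$$

Conjugation by $J$ turns the inversions $s_{e_{x+\delta}}\in G$ into the Euclidean reflections in the hyperplanes $(\xi,\delta)=\frac12$. These generate a subgroup of $\mathrm{Aut}(\Lambda)\ltimes\frac12\Lambda$, so each of its orbits has a point nearest the origin. That point satisfies all the inequalities $(\xi,\delta)\le\frac12$, since otherwise a reflection would bring it closer.

These reflections do not change the component $\xi^\perp$ of $\xi$ orthogonal to $N(x)$. Put $\Omega=\{\xi:|\xi^\perp|>2\}$. By (7), every point of the open set $J^{-1}\Omega$ is $G$-equivalent to a point of $D$. By Proposition 4, this open set misses $G\cdot\infty$.

Finally, $J(\Sigma\setminus\{x\})$ is an affine subspace parallel to $T_x\Sigma$. By hypothesis $\xi^\perp$ is unbounded on it, so it meets $\Omega$. ∎

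It remains to find a point $x$ as in Proposition 5.

## 5. Two facts about root lattices

For $x\in\Lambda$ put
$$N^+(x)=\{\delta\in R:\ x+\delta\in R+2\Lambda\}.$$
This set depends only on $x$ modulo $2\Lambda$. For $x\in\Lambda\cap\Pi$ we have $N(x)=N^+(x)$ in type I, and $N(x)=N^+(x)\cap w^\perp$ in types II and III.

**Lemma 6.** *Let $\Lambda$ be $A_m\subset\mathbb Z^{m+1}$ or $D_m\subset\mathbb Z^m$. If $x\in\Lambda$ has exactly four odd coordinates, then $x\notin R+2\Lambda$, and $N^+(x)$ spans a space of dimension at most $4$.*

*Proof.* Elements of $R+2\Lambda$ have exactly two odd coordinates. So $x\notin R+2\Lambda$, and every root in $N^+(x)$ is supported on the four odd coordinates of $x$. ∎

**Lemma 7.** *Let $x\in\Lambda\setminus2\Lambda$ have norm divisible by $4$. Then $x\notin R+2\Lambda$. There are orthonormal vectors $u_1,\dots,u_r$, with $r\ge0$, such that $2u_i\in x+2\Lambda$ and*
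$$N^+(x)=\{\pm u_i\pm u_j:\ i\ne j\}.$$
*Moreover:*

1. *If $r=m\ge3$, then $\Lambda$ is irreducible and $\det\Lambda\in\{1,4\}$.*
2. *In types II and III, if $x\in\Pi$, the signs of the $u_i$ can be chosen so that each $w_i=(u_i,w)$ is positive and lies in $\frac12+\mathbb Z$. Then*
$$N(x)=\{u_i-u_j:\ i\ne j,\ w_i=w_j\}.$$

*Proof.* The norm modulo $4$ is constant on cosets of $2\Lambda$, so $x\notin R+2\Lambda$.

Nonzero vectors of $2\Lambda$ have norm at least $8$. So if $z,z'\in x+2\Lambda$ have norm $4$ and $z'\neq\pm z$, then $|z\pm z'|^2\ge8$, which forces $z\perp z'$. Let $\pm2u_1,\dots,\pm2u_r$ be all the vectors of norm $4$ in $x+2\Lambda$.

The vectors $\pm u_i\pm u_j$ are roots. They lie in $N^+(x)$, because $x+(u_i+u_j)\equiv u_i-u_j$ modulo $2\Lambda$, and similarly for the other signs. Conversely, suppose $x+\delta\equiv\delta'$ with $\delta,\delta'\in R$. Then $\delta\pm\delta'\in x+2\Lambda$. Their norms are positive multiples of $4$ with sum $8$, so both equal $4$. Thus $\delta$, being half their sum, has the required form.

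If $r=m\geq 3$, then $\Lambda$ contains with finite index the irreducible lattice $D_m$, which has determinant $4$. This gives assertion 1.

For assertion 2, note that $(2u_i,w)\equiv(x,w)=1\pmod 2$, and use $N(x)=N^+(x)\cap w^\perp$. ∎

## 6. Types I and II

Assume $n\ge7$, so that $m\ge5$. Here $\Sigma=\Pi\cup\{\infty\}$. By Proposition 5(b), it suffices to find $x\in(\Lambda\cap\Pi)\setminus Y$ such that $N(x)$ spans a space of dimension less than $\dim\Pi$.

**The case $\ell\ge3$.** Take $x=\rho_0+\rho_1+\rho_2$. It lies in $\Pi$, since $(x,w)=1$ in type II. It is nonzero modulo $2$ in three components, whereas an element of $R+2\Lambda$ is nonzero modulo $2$ in only one. So $x\notin Y$ and $N(x)=\emptyset$.

**The case $\ell\le2$.** The roots orthogonal to $\rho$ contain a subsystem $A_2$. For $\ell=2$, take it in $X_1$. For $\ell=1$ and $\Lambda=A_m,D_m,E_6,E_7,E_8$, these roots form a system of type $A_{m-2}$, $A_1+D_{m-2}$, $A_5$, $D_6$, $E_7$ respectively, and each of these contains $A_2$.

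In type I, let $\beta$ be any root of this $A_2$, and put $x=\rho+\beta$. In type II, choose $\beta$ in this $A_2$ with $(\beta,w)$ even. This is possible because one root of $A_2$ is the sum of two others. Then put $x=\rho+\beta-(\beta,w)\rho$.

In both types $x\in\Pi$, and $x$ is congruent modulo $2\Lambda$ to the vector $\rho+\beta$ of norm $4$. So Lemma 7 applies, with $r\ge1$. The span of $N(x)$ has dimension at most $r$ in type I, and at most $r-1$ in type II. We are therefore done unless $r=m$.

If $r=m$, then $\Lambda$ is $D_m$ or $E_8$ by Lemma 7. For $D_m$, the root $\beta$ lies in the factor $D_{m-2}$, so $x$ has exactly four odd coordinates. Lemma 6 then contradicts $r=m\geq5$.

So $\Lambda=E_8$, and we are in type II. By Lemma 7, $N(x)$ spans $w^\perp$ only if all the $w_i$ are equal. In that case $w=w_1\sum u_i$ with $w_1\in\frac12+\mathbb Z$. Both $w$ and $\sum u_i$ lie in $\Lambda=\Lambda^*$, so $\frac12\sum u_i\in\Lambda$. Since $w$ is primitive, $w_1=\frac12$ and $|w|^2=2$.

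We have shown that $L\ne\Sigma$ in types I and II, unless $\Lambda=E_8$ and $|w|^2=2$.

**Lemma 8.** *If $\Lambda=E_8$ and $|w|^2=2$, then $(f,g)$ is one of the nine pairs of Theorem A.*

*Proof.* We are in type II, so $f_0=(1-t^2)h$ with $\deg h=6$. By (2), $f=(1-t)^3h$ and $g=(1+t)g_0$.

We first show that $g_0(\epsilon)=1$ for $\epsilon=\pm1$. Let $u$ satisfy $au=\epsilon u$ and $(u,\rho)=1$. Then $u\in\Lambda^*=\Lambda$. Suppose that a prime $\pi$ divides $g_0(\epsilon)$. Then some nonzero $z\in\Lambda/\pi\Lambda$ satisfies $as_\rho z=\epsilon z$, that is,
$$(a-\epsilon)z=(z,\rho)\,a\rho .$$
Pairing with $u$ gives $(z,\rho)=0$. Then $az=\epsilon z$, so $z$ is orthogonal modulo $\pi$ to every $\rho_k$. This contradicts unimodularity. So $g_0(\epsilon)=\pm1$, and the sign is positive because $g_0$ has no real root.

The term of (3) with $\zeta_j=-1$ has $\mu_j=1/|w|^2$. Comparing residues at $t=-1$ gives
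$$|w|^2=2h(-1)/g_0(-1).$$
Hence $h(-1)=1$.

For $q\geq3$, we have $\Phi_q(1)>1$ exactly when $q$ is a prime power, and $\Phi_q(-1)>1$ exactly when $q$ is twice a prime power. The polynomials $g_0$ and $h$ are squarefree, of degrees $8$ and $6$, and have no real roots. This leaves four possibilities for each. The table lists the arguments of their roots in the upper half-plane, divided by $2\pi$.

| $g_0$ | arguments | $h$ | arguments |
|---|---|---|---|
| $\Phi_{15}$ | $\frac1{15},\frac2{15},\frac4{15},\frac7{15}$ | $\Phi_7$ | $\frac17,\frac27,\frac37$ |
| $\Phi_{20}$ | $\frac1{20},\frac3{20},\frac7{20},\frac9{20}$ | $\Phi_9$ | $\frac19,\frac29,\frac49$ |
| $\Phi_{24}$ | $\frac1{24},\frac5{24},\frac7{24},\frac{11}{24}$ | $\Phi_3\Phi_5$ | $\frac15,\frac13,\frac25$ |
| $\Phi_{30}$ | $\frac1{30},\frac7{30},\frac{11}{30},\frac{13}{30}$ | $\Phi_3\Phi_{12}$ | $\frac1{12},\frac13,\frac5{12}$ |

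Of the sixteen combinations, those that interlace are exactly the nine in Theorem A. ∎

## 7. Type III

Here $m=n$ is odd, so $\ell$ is odd. The sphere $\Sigma=\{x\in\Pi:|x-c|=|c|\}$ has dimension $m-2$.

### 7.1. The case $\ell\ge3$, $m\ge5$

Let $c_i$ be the component of $c$ in $X_i\otimes\mathbb R$. We have
$$c=\varphi^\ell(c)=a^\ell c+2(\rho_0+\dots+\rho_{\ell-1}),$$
and $a^\ell$ preserves each component. So $a^\ell c_i=c_i-2\rho_i$ for $0\le i<\ell$. Take norms in this equation, and also pair it with $w$, using $a^\ell w=-w$. This gives
$$|\rho_i-c_i|^2=|c_i|^2-2,\qquad (\rho_i-c_i,w)=0. \tag{8}$$

Let $E'$ be the span of $X_2,\dots,X_{\ell-1}$, and put $c'=c-c_0-c_1\in E'$. By (8), the point
$$x=\rho_0+\rho_1+c'+\xi$$
lies on $\Sigma$ whenever $\xi\in E'\cap w^\perp$ and $|\xi|^2=|c'|^2+4$.

We have $\dim E'=(\ell-2)m/\ell\ge3$, since either $\ell\ge5$, or $\ell=3$ and $m\ge9$. So there are uncountably many such $\xi$. Choose one with $c'+\xi\notin\Lambda$.

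Let $y\in Y$. For at least one $i\in\{0,1\}$, the $i$-th component of $y$ lies in $2X_i$. That component contributes at least $2$ to $|x-y|^2$. The $E'$-component contributes a positive amount. Hence $|x-y|^2>2$, and Proposition 5(a) applies.

It remains to treat $\ell=1$ with $m\ge7$. Then $\Lambda$ is $A_m$, $D_m$ or $E_7$. In the first two cases it suffices to find $x\in\Lambda\cap\Sigma$ with exactly four odd coordinates. Indeed, $\dim\Sigma\ge5$, so Lemma 6 and Proposition 5(b) then apply. We write $\varepsilon_i$ for the standard basis vectors.

### 7.2. The case $\Lambda=A_m$, $m\ge7$

Write $m+1=2k$, so that $k\ge4$. Every automorphism of $A_m$ is a permutation of the coordinates, up to an overall sign. By duality we may assume that $a$ is a permutation. It has no fixed vector in $E$, so it is a $2k$-cycle.

Label the coordinates by $\mathbb Z/2k$ so that $a\varepsilon_i=\varepsilon_{i+1}$ and $\rho=\varepsilon_j-\varepsilon_0$, with $0<j<2k$. The vector $w$ is proportional to $\sum(-1)^i\varepsilon_i$. Since $(\rho,w)\ne0$, the integer $j$ is odd.

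Use the coordinate $x'=x+2(\varepsilon_0+\dots+\varepsilon_{j-1})$. This translation does not change parities, and it turns $\varphi$ into $a$. The sphere $\Sigma$ becomes
$$\sum_{i\text{ even}}x'_i=\sum_{i\text{ odd}}x'_i=j,\qquad |x'|^2=4j .$$
We need an integer solution with exactly four odd entries. The substitution $x'_i\mapsto2-x'_i$ replaces $j$ by $2k-j$ in these equations, so we may assume $j\le k$.

In the even and odd positions respectively, put
$$(1,2,\dots,2,0,\dots,0)\qquad\text{and}\qquad(1,1,-1,2,\dots,2,0,\dots,0),$$
each with $(j-1)/2$ entries equal to $2$. These fit, because $3+(j-1)/2\le k$ when $j\le k$ is odd and $k\ge4$. Each part has sum $j$, and their norms are $2j-1$ and $2j+1$. This is the required point.

### 7.3. The case $\Lambda=D_m$, $m\ge7$

Now $a$ is a signed permutation. The orbit of $\rho$ spans $E$, so the underlying permutation has at most two cycles. If it has two, then $\rho$ has one nonzero coordinate in each, and $-as_\rho$ has a single cycle. By duality we may therefore assume that $a$ has a single cycle. The product of its signs is $-1$, because $a$ has no fixed vector.

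After relabelling and changing signs, $a\varepsilon_i=\varepsilon_{i+1}$ with the convention $\varepsilon_{i+m}=-\varepsilon_i$, and $\rho=\varepsilon_j-\varepsilon_0$ with $0<j<2m$, $j\neq m$. If $j>m$, then $\rho=\varepsilon_m-\varepsilon_{j-m}$, and we shift the labels. So we may assume $0<j<m$. The vector $w$ is proportional to $\sum_{i=0}^{m-1}(-1)^i\varepsilon_i$, so $j$ is odd.

In the coordinate $x'=x+2(\varepsilon_0+\dots+\varepsilon_{j-1})$, the map $\varphi$ becomes $a$, and $\Sigma$ becomes
$$\sum_{i=0}^{m-1}(-1)^ix'_i=0,\qquad|x'|^2=4j .$$
For $j=1$, take the sequence $((-1)^ix'_i)$ to be $(1,1,-1,-1,0,\dots,0)$. For $j\ge3$, take it to be
$$(3,-1,-1,-1,\ 2,-2,\dots,2,-2,\ 0,\dots,0),$$
with $(j-3)/2$ pairs $(2,-2)$. This uses $j+1\le m$ coordinates and has norm $12+4(j-3)=4j$. In both cases we obtain a point of $\Lambda\cap\Sigma$ with exactly four odd coordinates.

### 7.4. The case $\Lambda=E_7$

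From $|2S_k-c|=|c|$ we get $(S_k,c)=|S_k|^2\in2\mathbb Z$. The $S_k$ generate $\Lambda$, so $c\in2\Lambda^*\subset\Lambda$.

Since $(c/2,w)=\frac12$, both $c/2$ and $w$ lie in $\Lambda^*\setminus\Lambda$. All vectors in that coset have norm $\equiv\frac32\pmod2$. Hence
$$|c|^2\equiv|2w|^2\equiv6\pmod 8. \tag{9}$$

The element $-a$ lies in $\mathrm{Aut}(E_7)$, which is the Weyl group, and its fixed space is $\mathbb Rw$. The stabiliser of $w$ in the Weyl group is a parabolic subgroup, generated by reflections. So the roots orthogonal to $w$ form a parabolic subsystem of rank $6$.

Deleting any one node from the $E_7$ diagram leaves a diagram that contains $A_3$. So $\Lambda\cap w^\perp$ contains a copy of $A_3=D_3$. By (9) and the three-square theorem, this copy contains a vector $\nu$ with $|\nu|^2=|c|^2$.

Put $x=c+\nu\in\Lambda\cap\Sigma$. Then $|x|^2=2(x,c)$ is divisible by $4$, and $x\notin2\Lambda$ because $(x,w)=1$. So Lemma 7 applies. It gives $x\notin Y$, and $r\le6$ because $\det E_7=2$. By assertion 2 of that lemma, $N(x)$ has rank at most $5$, and if the rank is $5$ then $N(x)$ is a root system of type $A_5$.

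Suppose that the $5$-dimensional space $T_x\Sigma=\{w,\nu\}^\perp$ lies in the span of $N(x)$. Then the two spaces are equal, and
$$A_5\perp\mathbb Z\nu\perp\mathbb Z(2w)$$
is a sublattice of finite index in $E_7$. The square of the index is
$$\tfrac12\cdot 6\,|\nu|^2\,|2w|^2=3\,|c|^2\,|2w|^2 .$$
By (9), this is $4$ times an integer $\equiv3\pmod4$, so it is not a square. This contradiction shows that Proposition 5(b) applies.

## 8. Proofs of the theorems

*Proof of Theorem A.* By §2, after passing to an equivalent pair, the group is of type I, II or III. Section 6 gives $L\ne\Sigma$ in types I and II, apart from the nine listed pairs. Section 7 gives $L\neq\Sigma$ in type III. ∎

*Proof of Theorem B.* Here $f(1)=0$, so the pair is normalised as in §2.1. Equation (2) gives
$$g_0/f_0=(1-t^5)/(1+t^5).$$
So the group is of type III with $m=5$, and $b_1=\dots=b_4=0$. Thus $\Lambda=A_1^5$ and $\ell=5$, and §7.1 applies. ∎

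**Remark.** The proof does not use the classification into seven families for $n>9$ in [FMS, §2.3]. That list appears to omit some pairs whose lattice $\Lambda$ is a power of an exceptional root lattice. An example is $f=(1-t)^3\Phi_4\Phi_5\Phi_{10}$, $g=(1+t)\Phi_9\Phi_{18}$, which has signature $(12,1)$ by [BH, Theorem 4.5]. Theorem A covers such pairs as well.

## References

[BH] F. Beukers and G. Heckman, *Monodromy for the hypergeometric function ${}_nF_{n-1}$*, Invent. Math. 95 (1989), 325–354.

[BN] J. Bajpai and M. Nitsche, *Thin monodromy in O(5)*, arXiv:2204.11770.

[Bo] N. Bourbaki, *Lie Groups and Lie Algebras, Chapters 4–6*, Springer, 2002.

[BS] J. Bajpai and S. Singh, *On orthogonal hypergeometric groups of degree five*, arXiv:1706.08791.

[C] J. H. Conway, *The automorphism group of the 26-dimensional even unimodular Lorentzian lattice*, J. Algebra 80 (1983), 159–163.

[CS] J. H. Conway and N. J. A. Sloane, *Sphere Packings, Lattices and Groups*, 3rd ed., Springer, 1999.

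[FMS] E. Fuchs, C. Meiri and P. Sarnak, *Hyperbolic monodromy groups for the hypergeometric equation and Cartan involutions*, J. Eur. Math. Soc. 16 (2014), 1617–1671. Numbering follows arXiv:1305.0729.

[K] V. G. Kac, *Infinite Dimensional Lie Algebras*, 3rd ed., Cambridge University Press, 1990.

[KK] E. Klimenko and N. Kopteva, *All discrete $\mathcal{RP}$ groups whose generators have real traces*, arXiv:math/0301346.
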